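\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\G{\mathbf G_\mu}
\def\D{\mathbf D}
\newcommand{\p}{\partial}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\operatorname{Id}}

\begin{document}
\title[Which flows are magnetic]{On the range of the magnetic ray transform on closed surfaces, and which flows are magnetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a magnetic system on a closed surface in which every magnetic geodesic has conjugate points, we describe the range of the attenuated ray transform on functions and $1$-forms. We then solve the nonlinear range problem: every nearby Hamiltonian flow is smoothly orbit equivalent to a magnetic flow. Likewise, the geodesic flow of a reversible Finsler metric close to a positively curved Riemannian metric on $S^2$ is smoothly conjugate to a Riemannian geodesic flow. We deduce that there are smooth convex surfaces whose geodesic flow has positive Liouville entropy, that the closed geodesics of a generic convex surface are dense in its unit tangent bundle, and that no convex surface is determined by its geodesic flow.
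\end{abstract}

\maketitle

\section{Introduction}
\subsection{Magnetic flows}
Let $(M,g)$ be a closed, connected, oriented Riemannian surface with Gaussian curvature $K$ and unit circle bundle $\pi:SM\to M$. A $2$-form $\Omega=\lambda\,d\Vol_g$ turns it into a {\it\bfseries magnetic system} $(M,g,\Omega)$. The {\it\bfseries magnetic geodesics} are the unit speed curves with geodesic curvature $\lambda$. Their velocities are the orbits of the {\it\bfseries magnetic flow} $\varphi_t$ on $SM$, whose generator is
$$
\G=X+\lambda V.
$$
Here $X$ generates the geodesic flow and $V$ generates the rotations of the fibres. If $\alpha$ is the canonical $1$-form, $\alpha_{(x,v)}(\xi)=\langle v,d\pi\,\xi\rangle$, then $\G$ spans the kernel of the closed $2$-form
$$
\omega=-d\alpha+\pi^*\Omega.
$$
This is the restriction to $SM$ of the twisted symplectic form of $TM$.

Put $X_\perp=[V,X]$. Along an orbit of $\varphi_t$ we have the Jacobi equation
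\begin{equation}\label{jacobi}
\ddot y+\mathbb K y=0,\qquad \mathbb K:=K-X_\perp\lambda+\lambda^2.
\end{equation}
The orbit has conjugate points if some nontrivial solution of \eqref{jacobi} vanishes twice.

\begin{Definition}{\rm
A magnetic system is {\em\bfseries focusing} if every orbit of its flow has conjugate points. A metric $g$ is focusing if $(M,g,0)$ is.}
\end{Definition}

This is an open condition, and it holds whenever $\mathbb K>0$. So every metric of positive curvature on $S^2$ is focusing, and so is $(M,g,c\,\Omega)$ on any surface if $\Omega$ has no zeros and $c$ is large. By a {\it\bfseries convex surface} we mean $S^2$ with a smooth metric of positive curvature. These are the smooth ovaloids of $\R^3$ \cite{Ni}. Throughout, closeness refers to the $C^\infty$ topology.

\subsection{The ray transform and the range problem}
Let $A$ be a unitary connection and $\Phi$ a skew-Hermitian Higgs field on $M\times\C^n$. We regard both as $\mathfrak u(n)$-valued functions on $SM$, and set
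$$
\D=\G+A+\Phi.
$$
On a surface with boundary, the attenuated ray transform measures the failure of a function to be of the form $\D u$ with $u=0$ on the boundary. We carry this description over to closed surfaces.

\begin{Definition}{\rm
The {\em\bfseries attenuated magnetic ray transform} $I_{A,\Phi}h$ of $h\in C^\infty(SM,\C^n)$ is the class of $h$ modulo $\D\,C^\infty(SM,\C^n)$. Its restrictions to functions and to $1$-forms on $M$ are denoted by $I^0_{A,\Phi}$ and $I^1_{A,\Phi}$.}
\end{Definition}

When $A=\Phi=0$ this class determines the integrals of $h$ over all closed orbits and against all invariant measures.

On simple surfaces with boundary, the range of the ray transform was described by Pestov and Uhlmann \cite{PU}, and with a connection by Paternain, Salo and Uhlmann \cite{PSU}. Ainsworth and Assylbekov \cite{AA} described the range of $I^0_{A,\Phi}+I^1_{A,\Phi}$ for simple magnetic systems. Behind these results lies a nonlinear question. Without attenuation, $I^0+I^1$ is the linearization of the map which sends a conformal factor and a magnetic potential to the resulting dynamics, cf. \cite{DPSU}. To describe the range of that map is to decide which flows are magnetic flows, and which are Riemannian geodesic flows.

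The question matters in dynamics. A Hamiltonian can be perturbed in a small region of phase space. A perturbation of a metric affects all directions over its support. For this reason several phenomena known for Finsler metrics or Reeb flows have been out of reach for Riemannian metrics; see \cite{BI,BM,Ri}.

\subsection{Structure of the paper}
We show that near a focusing system the two kinds of perturbation produce the same dynamics. Section~\ref{2} collects the tools and ends with the main results, Theorems~\ref{linear}, \ref{main} and \ref{flexible}. In Section~\ref{3} we derive their consequences for entropy, closed geodesics and ergodicity. Section~\ref{4} treats the surjectivity properties of the transport operator and contains the proof of Theorem~\ref{linear}. Theorems~\ref{main} and \ref{flexible} are proved in Sections~\ref{5} and \ref{6}.

\section{Preliminaries}\label{2}
\subsection{Geometry and Fourier analysis on \texorpdfstring{$SM$}{SM}}
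The frame $(X,X_\perp,V)$ satisfies
\begin{equation}\label{structure}
[V,X]=X_\perp,\qquad [V,X_\perp]=-X,\qquad [X,X_\perp]=KV.
\end{equation}
We give $SM$ the metric in which this frame is orthonormal. Its volume is the Liouville measure, and $\D$ is skew-adjoint on $L^2(SM,\C^n)$. Let $\Delta\ge0$ be the Laplacian, $\Lambda=(1+\Delta)^{1/2}$, and $\|u\|_s=\|\Lambda^su\|_{L^2}$. By \eqref{structure}, $V$ is a Killing field, so it commutes with $\Delta$.

Write $u=\sum_k u_k$ with $-iVu_k=ku_k$. Let $\Pi_{\ge m}$ and $\Pi_{\le m}$ be the projections onto the indicated modes. They commute with $\Lambda$, and hence are bounded on every $H^s$. We say that $f$ has {\it\bfseries degree one} if $f_k=0$ for $|k|\geq 2$. Equivalently, $f$ is the sum of a function and a $1$-form on $M$.

A vector field $Y=X+\kappa V$, with $\kappa$ real and of degree one, will be called {\it\bfseries admissible}. Such a field changes the index of a mode by at most one \cite{GK}. Therefore
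\begin{equation}\label{shift}
\Pi_{\ge2}\,Y\,\Pi_{\le0}=0,\qquad \Pi_{\le-2}\,Y\,\Pi_{\ge0}=0,
\end{equation}
and the same is true of $\D$.

The flip $\iota(x,v)=(x,-v)$ is an isometry of $SM$ which preserves $V$ and changes the signs of $X$, $X_\perp$ and $\alpha$. The words even and odd refer to $\iota$.

\subsection{Conjugate points and covectors}
Let $\hat\varphi_t$ be the lift of $\varphi_t$ to $T^*(SM)$, and put $\rho(\xi)=\xi(V)$. A nonzero covector $\xi$ is {\it\bfseries characteristic} if $\xi(\G)=0$. This property is preserved by $\hat\varphi_t$.

\begin{Lemma}\label{control}
If $(M,g,\Omega)$ is focusing, there is $T>0$ such that, for every characteristic $\xi$, the function $t\mapsto\rho(\hat\varphi_t\xi)$ takes both signs on every interval of length $T$. Its zeros are simple.
\end{Lemma}
\begin{proof}
For any vector field $Z$ we have $\frac d{dt}(\hat\varphi_t\xi)(Z)=(\hat\varphi_t\xi)([\G,Z])$. By \eqref{structure},
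$$
[\G,V]=-X_\perp,\qquad [\G,X_\perp]=\mathbb KV-\lambda\G.
$$
So $y(t)=\rho(\hat\varphi_t\xi)$ solves \eqref{jacobi}, with $(y(0),\dot y(0))=(\xi(V),-\xi(X_\perp))\ne0$. In particular its zeros are simple. The orbit has conjugate points, so $y$ has a zero by Sturm's separation theorem, and $y$ changes sign there. The unit characteristic covectors form a compact set. Hence there is $T$ such that $y$ takes both signs on $(-T/2,T/2)$ for all $\xi$. Replacing $\xi$ by $\hat\varphi_s\xi$ gives the other intervals.
\end{proof}

\subsection{Conformal magnetic systems and Finsler metrics}\label{2.3}
For a real function $\sigma$ and a real $1$-form $a$ on $M$, set
$$
\theta_{\sigma,a}=e^\sigma\alpha+\pi^*a,\qquad \omega_{\sigma,a}=-d\theta_{\sigma,a}+\pi^*\Omega.
$$
We identify the unit circle bundles of all metrics with $SM$ by rescaling. Then $\omega_{\sigma,a}$ is the $2$-form of the magnetic system $(M,e^{2\sigma}g,\Omega-da)$.

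Let $(\alpha,\alpha_\perp,\alpha_V)$ be the coframe dual to $(X,X_\perp,V)$, and write $\Omega-da=\lambda_a\,d\Vol_g$. Since $d\alpha=\alpha_V\wedge\alpha_\perp$ and $\pi^*d\Vol_g=\alpha\wedge\alpha_\perp$, we have
$$
\omega_{\sigma,a}=\big((\lambda_a+e^\sigma X_\perp\sigma)\alpha-e^\sigma\alpha_V\big)\wedge\alpha_\perp.
$$
Thus the kernel of $\omega_{\sigma,a}$ is spanned by the admissible field
\begin{equation}\label{Y}
Y_{\sigma,a}=X+(X_\perp\sigma+e^{-\sigma}\lambda_a)V.
\end{equation}

The geodesic flow of a Finsler metric $F$ is the Reeb flow of its Hilbert form $\theta_F=\sum_j(\p F/\p v^j)\,dx^j$, which we regard as a contact form on $SM$. If $F$ is reversible, then $\iota^*\theta_F=-\theta_F$. The Randers metric $e^\sigma|v|+a(v)$ has Hilbert form $\theta_{\sigma,a}$. Its geodesics are, up to parametrization, those of the magnetic system $(M,e^{2\sigma}g,-da)$.

\subsection{Tame maps}
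We use the language of Hamilton \cite{Ha}. Spaces of smooth sections over compact manifolds, possibly with boundary, are tame, and so are their tame direct summands. Nonlinear differential operators, composition with diffeomorphisms and inversion of diffeomorphisms are smooth tame maps. So are pseudodifferential operators and the projections $\Pi_{\ge m}$. We also need the following two theorems.

\begin{itemize}
\item[(T1)] Suppose that a smooth tame family of linear maps is invertible, and that the family of inverses is continuous and satisfies tame estimates. Then the family of inverses is smooth tame \cite[Theorem~II.3.1.1]{Ha}.
\item[(T2)] Let $P$ be a smooth tame map, defined near a point $x_0$ of a tame space and with values in a tame space. If $DP$ has a smooth tame family of right inverses, then $P$ has a smooth right inverse near $P(x_0)$ which sends $P(x_0)$ to $x_0$ \cite[Theorem~III.1.1.3]{Ha}.
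\end{itemize}

\subsection{Range description}
Define
$$
\mathfrak N_{A,\Phi}=\{w\in C^\infty(SM,\C^n):\ \D w=0,\ w_{-1}=w_0=w_1=0\}.
$$

\begin{Theorem}\label{linear}
Let $(M,g,\Omega)$ be focusing, $A$ a unitary connection and $\Phi$ a skew-Hermitian Higgs field. Then $\mathfrak N_{A,\Phi}$ is finite dimensional. For $h\in C^\infty(SM,\C^n)$, the class $I_{A,\Phi}h$ lies in the range of $I^0_{A,\Phi}+I^1_{A,\Phi}$ if and only if $h$ is orthogonal to $\mathfrak N_{A,\Phi}$.

Moreover $\mathfrak N_{0,0}=0$. Thus every smooth function on $SM$ can be written as
\begin{equation}\label{decomposition}
h=\G u+f,
\end{equation}
with $u$ smooth and $f$ the sum of a smooth function and a smooth $1$-form on $M$.
\end{Theorem}

Some hypothesis is needed. On a flat torus with angle $\vartheta$ in the fibres, the first integral $\cos2\vartheta$ is orthogonal to every function of the form \eqref{decomposition}.

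Our main result is the nonlinear counterpart of \eqref{decomposition}. In it, $\psi$ denotes a diffeomorphism of $SM$.

\begin{Theorem}\label{main}
Let $(M,g,\Omega)$ be a focusing magnetic system.
\begin{itemize}
\item[(a)] For every real $1$-form $\beta$ on $SM$ sufficiently close to $0$ there are $\sigma,a,\psi$ with
$$
\psi^*\omega_{\sigma,a}=\omega+d\beta.
$$
\item[(b)] Suppose that $\Omega=-da_0$ with $|a_0|_g<1$. For every real $1$-form $\theta$ sufficiently close to $\theta_{0,a_0}$ there are $\sigma,a,\psi$ with $\psi^*\theta_{\sigma,a_0+a}=\theta$.
\item[(c)] Suppose that $\Omega=0$. For every real $1$-form $\theta$ sufficiently close to $\alpha$ with $\iota^*\theta=-\theta$ there are $\sigma,\psi$ with $\psi^*(e^\sigma\alpha)=\theta$.
\end{itemize}
In each case $\sigma,a,\psi$ depend smoothly on the given form, and they equal $0,0,\id$ for the unperturbed one.
\end{Theorem}

If a Hamiltonian on $TM$ is close to $|v|^2/2$, its level set $1/2$ is a radial graph over $SM$, and the twisted symplectic form restricts to it as $\omega+d\beta$ with $\beta$ small. So (a) says that its flow on this level is smoothly orbit equivalent to a magnetic flow. By (b), the geodesic flow of a Finsler metric close to a focusing Randers metric is smoothly conjugate to that of a Randers metric. By (c), \emph{the geodesic flow of a reversible Finsler metric close to a convex surface is smoothly conjugate to the geodesic flow of a convex surface}. The conjugacies in (b) and (c) preserve time and the Liouville measure.

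The metric which realizes a given flow is never unique.

\begin{Theorem}\label{flexible}
Let $g$ be a focusing metric on $S^2$ and let $k\ge1$. There are smooth families of functions $\sigma_s$ and diffeomorphisms $\psi_s$, defined for small $s\in\R^k$, with $\sigma_0=0$, $\psi_0=\id$ and
$$
\psi_s^*(e^{\sigma_s}\alpha)=\alpha,
$$
such that $e^{2\sigma_s}g$ is not isometric to $g$ for $s\ne0$. In particular, these metrics have smoothly conjugate geodesic flows and the same length spectrum.
\end{Theorem}

For the round sphere, the linear statement for even $h$ comes down to the invertibility of the Funk transform on even functions. The round case of Theorem~\ref{flexible} follows from Guillemin's construction of Zoll metrics \cite{Gu} and Weinstein's observation that their flows are conjugate \cite{We}. Guillemin's use of the Nash--Moser theorem is the model for ours. Zoll magnetic systems were constructed by this method in \cite{ABB}; see also \cite{BP}. In these works all orbits are closed. We make no assumption of periodicity or integrability.

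Theorem~\ref{flexible} contrasts with the rigidity of negatively curved and Anosov surfaces \cite{Cr,Ot,GLP}. It also contrasts with the recent lens rigidity theorem for non-trapping surfaces with strictly convex boundary \cite{Lens}, where conjugate points are allowed. Burago and Ivanov \cite{BI} realized small perturbations of lens maps by Finsler metrics. We know of no earlier theorem realizing an open set of flows by Riemannian metrics or magnetic systems on a surface.

The difficulty is that the equation $\G u=h$ has small divisors and infinitely many obstructions, which change wildly with the flow. The key idea is to ask only that $h-\G u$ have no modes above $1$. By Lemma~\ref{control}, the flow carries every characteristic covector into the region $\rho<0$, which is where the negative modes live. So $h$ can be transported into the negative modes in a bounded time, and no small divisors occur. We implement this with the control operator of the Hilbert uniqueness method under a geometric control condition, as in \cite{BLR,DL}. The remaining finite dimensional obstruction vanishes because fibrewise holomorphic first integrals can be multiplied, a structure which is central in \cite{BLP}. The cancellation of singularities at conjugate points that underlies Theorem~\ref{flexible} was studied for surfaces with boundary in \cite{MSU}.

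\section{Dynamics of convex surfaces}\label{3}
Metrics on $S^2$ whose geodesic flow has positive entropy with respect to the Liouville measure were found by Donnay \cite{Do} and by Burns and Gerber \cite{BG}. They have regions of negative curvature. Knieper and Weiss \cite{KW} found convex surfaces with positive topological entropy. Burago and Ivanov \cite{BI} obtained positive Liouville entropy for Finsler metrics near the round $S^4$. Whether positive Liouville entropy can occur for a Riemannian metric of positive curvature is a long-standing question; see \cite{BM}.

\begin{Theorem}\label{entropy}
There are Riemannian metrics on $S^2$, arbitrarily close to the round metric, whose geodesic flow has positive entropy with respect to the Liouville measure.
\end{Theorem}
\begin{proof}
Let $g$ be the round metric. Its geodesic flow is a free circle action, and $\iota$ acts on the sphere of orbits as the antipodal map. Choose an open disk $D'$ in this sphere whose closure is disjoint from its antipodal image. The orbits in $D'$ form a solid torus $D'\times\R/2\pi\mathbb Z$. On it $\alpha=dt+\beta$, where $d\beta$ is an area form on $D'$. We may take $D'$ to be a round disk in Darboux coordinates. Let $D\subset D'$ be a smaller closed disk.

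Berger and Turaev \cite{BT} proved that there are area preserving diffeomorphisms $F_j$ of $D$ which converge to the identity in $C^\infty$ and have positive entropy with respect to area. For large $j$, the map $F_j$ has a generating function $S_j$, with $S_j\to0$. Extend $S_j$ to a function supported in a fixed compact subset of $D'$, keeping this convergence. Let $r:[0,2\pi]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $2\pi$. The functions $r(t)S_j$ generate an isotopy from the identity to an extension of $F_j$. This isotopy is the flow of a vector field $W_j$ with $i_{W_j}d\beta=dH_j(t,\cdot)$, where $H_j\to0$ has compact support in $D'\times(0,2\pi)$.

Put $\theta_j=\alpha+H_j\,dt$ on the solid torus. Define $\theta_j$ on its image under $\iota$ by the rule $\iota^*\theta_j=-\theta_j$, and let $\theta_j=\alpha$ elsewhere. Then $\theta_j\to\alpha$. On the solid torus the kernel of $d\theta_j$ is spanned by $\p_t+W_j$. So the Reeb orbits through $D\times\{0\}$ form an invariant set of positive volume. On this set the Reeb flow, with the measure $|\theta_j\wedge d\theta_j|$, is a suspension of $F_j$ with the area measure. By Abramov's formula it has positive entropy.

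By Theorem~\ref{main}(c), $\theta_j=\psi_j^*(e^{\sigma_j}\alpha)$ for large $j$, with $\sigma_j\to0$. The metrics $e^{2\sigma_j}g$ have the required property.
\end{proof}

Next we consider the problem, going back to Poincar\'e, of the density of periodic orbits. Irie \cite{Ir} proved that the periodic orbits of a generic Reeb flow in dimension three are dense. For a generic Riemannian surface he obtained density of the closed geodesics in $M$, which is weaker than density in $SM$. Rifford \cite{Ri} proved a closing lemma in $SM$ for $C^1$-small perturbations of the metric.

\begin{Theorem}\label{dense}
For a $C^\infty$-generic focusing metric on $S^2$, and in particular for a generic convex surface, the periodic orbits of the geodesic flow are dense in $SM$. More precisely, there are closed geodesics $\gamma_j$, of lengths $\ell_j$, such that for all $h\in C^\infty(SM)$
$$
\lim_{N\to\infty}\frac{\sum_{j\le N}\int_0^{\ell_j}\big(h(\gamma_j,\dot\gamma_j)+h(\gamma_j,-\dot\gamma_j)\big)\,dt}{2\sum_{j\le N}\ell_j}=\frac1{\Vol(SM)}\int_{SM}h.
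$$
\end{Theorem}
\begin{proof}
Li and Staffa \cite{LS} proved that a generic metric on a closed surface has a sequence of closed geodesics for which this formula holds whenever $h$ is a function on $M$. Suppose that such a metric is focusing. Both sides of the formula vanish for odd $h$. If $h$ is even, the even part of \eqref{decomposition} reads $h=Xu+f$, where now $u$ is odd and $f$ is a function on $M$. Both sides vanish on $Xu$, and they agree on $f$.
\end{proof}

Finally, Katok \cite{Ka} constructed non-reversible Finsler metrics on $S^2$, arbitrarily close to the round metric, whose geodesic flows are ergodic. Theorem~\ref{main}(b) with $a_0=0$ applies to them. Since ergodicity is preserved by time changes, we obtain the following.

\begin{Theorem}\label{ergodic}
There are magnetic systems $(S^2,g,\Omega)$ with ergodic magnetic flow, for which $g$ is arbitrarily close to the round metric and $\Omega$ is exact and arbitrarily small.
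\end{Theorem}

\begin{Remark}{\rm
Katok's examples are not reversible, so this argument does not give a convex surface with ergodic geodesic flow. Also, Theorem~\ref{main} is local in the space of flows. We do not claim that every positively curved reversible Finsler metric on $S^2$ has a Riemannian geodesic flow.}
\end{Remark}

\section{Surjectivity properties of the transport operator}\label{4}
In this section $(M,g,\Omega)$ is focusing and $T$ is given by Lemma~\ref{control}.

\subsection{The control operator}
Fix $\chi\in C^\infty(\R)$ with $\chi>0$ on $(-\infty,0)$ and $\chi=0$ on $[0,\infty)$. The operators $\Lambda$ and $-iV$ are self-adjoint and commute, and $\Lambda$ is elliptic. By the functional calculus of \cite{St}, see also \cite[Chapter~XII]{T1},
$$
\mathcal C_\pm:=\chi(\pm iV\Lambda^{-1})
$$
are pseudodifferential operators of order zero with principal symbols $\chi(\mp\rho/|\xi|)$. Put
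$$
\mathcal C=\mathcal C_-+\Pi_{\le1}e^{-\Delta}.
$$
The second term is smoothing. On the joint eigenspace where $-iV=k$ and $\Delta=m$, the operator $\mathcal C$ is multiplication by a nonnegative number, which is zero exactly when $k\ge2$. Hence
\begin{equation}\label{C}
\mathcal C\ge0,\qquad \Pi_{\ge2}\,\mathcal C=0,\qquad \ker\mathcal C=\ker\Pi_{\le1}.
\end{equation}

Let $U(t)=e^{t\D}$. This is the pull-back by $\varphi_t$ followed by multiplication by a smooth unitary matrix. Define
\begin{equation}\label{Gamma}
\Gamma=\int_0^TU(-t)\,\mathcal C\,U(t)\,dt-\D B,\qquad B=\Lambda^{-2}\D.
\end{equation}
Let $\mathfrak N^+$ be the space of smooth solutions of $\D w=0$ with $\Pi_{\le1}w=0$. Let $\mathfrak N^-$ be the space of those with $\Pi_{\ge-1}w=0$.

\begin{Proposition}\label{elliptic}
The operator $\Gamma$ is a self-adjoint elliptic pseudodifferential operator of order zero, and $\ker\Gamma=\mathfrak N^+$. If $A=\Phi=0$, then $\mathfrak N^+=0$.
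\end{Proposition}
\begin{proof}
By the invariance of pseudodifferential operators under diffeomorphisms, $\Gamma$ has order zero and scalar principal symbol
$$
\int_0^T\chi\left(\frac{\rho(\hat\varphi_{-t}\xi)}{|\hat\varphi_{-t}\xi|}\right)dt+\frac{\xi(\G)^2}{|\xi|^2}.
$$
Both terms are nonnegative. The first is positive if $\xi$ is characteristic, by Lemma~\ref{control}, and the second is positive otherwise. So $\Gamma$ is elliptic, and its kernel is a finite dimensional space of smooth functions.

As $\D$ is skew-adjoint, $\Gamma$ is self-adjoint and
$$
\langle\Gamma w,w\rangle=\int_0^T\langle\mathcal C\,U(t)w,U(t)w\rangle\,dt+\|\Lambda^{-1}\D w\|_0^2.
$$
If $\Gamma w=0$, it follows that $\D w=0$ and $\mathcal Cw=0$. By \eqref{C} this means that $w\in\mathfrak N^+$. The converse is clear.

Now let $A=\Phi=0$. We may take $n=1$. Suppose that $0\ne w\in\mathfrak N^+$, and let $w_m$ be its lowest nonzero mode, so that $m\ge2$. For $j\ge1$, the power $w^j$ is a first integral whose lowest nonzero mode is $(w_m)^j$, of index $jm$. These powers are linearly independent elements of $\mathfrak N^+$. This contradicts finite dimensionality.
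\end{proof}

For a function $q$ on $SM$, let $z$ and $y$ solve
\begin{equation}\label{system}
\p_tz=\D z,\quad z(0)=q;\qquad \p_ty=\D y-\mathcal Cz,\quad y(T)=0,
\end{equation}
and put
\begin{equation}\label{S}
Sq=-\int_0^Ty(t)\,dt-Bq.
\end{equation}
Duhamel's formula gives $y(0)=\int_0^TU(-t)\,\mathcal C\,U(t)q\,dt$. Integrating the equation for $y$ over $[0,T]$, we obtain $\Gamma q=\D Sq+\mathcal C\int_0^Tz\,dt$. By \eqref{C},
\begin{equation}\label{key}
\Pi_{\ge2}\,(\Gamma q-\D Sq)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{linear}]
Reversing the sign of $V$ in the construction above gives the corresponding statements for $\mathfrak N^-$. This is allowed because Lemma~\ref{control} provides both signs of $\rho$. If $w\in\mathfrak N_{A,\Phi}$, then $\D\Pi_{\ge2}w$ has only positive modes and $\D\Pi_{\le-2}w$ has only negative modes, so both vanish. Thus $\mathfrak N_{A,\Phi}=\mathfrak N^+\oplus\mathfrak N^-$. By Proposition~\ref{elliptic}, this space is finite dimensional, and it is zero if $A=\Phi=0$.

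If $h=\D u+f$ with $f$ of degree one, then $h$ is orthogonal to $\mathfrak N_{A,\Phi}$. Conversely, suppose that $h$ is orthogonal to $\mathfrak N_{A,\Phi}$. By Proposition~\ref{elliptic} there is a smooth $q$ with $\Gamma q=h$. Set $u^+=\Pi_{\ge1}Sq$. By \eqref{key} and \eqref{shift}, $\Pi_{\ge2}(h-\D u^+)=0$. In the same way we find $u^-$, with only negative modes, such that $\Pi_{\le-2}(h-\D u^-)=0$. Using \eqref{shift} once more, we see that $h-\D(u^++u^-)$ has degree one.
\end{proof}

\subsection{Addendum on tame estimates}
From now on $A=\Phi=0$ and $n=1$. We need to solve \eqref{decomposition} for all nearby flows, with tame dependence on the flow.

\begin{Proposition}\label{tame}
There are a neighbourhood $\mathcal U$ of $\G$ in the space of real vector fields on $SM$ and a smooth tame family of linear operators $R_Y$ on $C^\infty(SM,\C)$, $Y\in\mathcal U$, such that
$$
\Pi_{\ge2}\,(h-YR_Yh)=0.
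$$
Each $R_Y$ extends to a bounded operator on every $H^s$, $s\in\R$.
\end{Proposition}
\begin{proof}
Keep $\mathcal C$, $T$ and $B=\Lambda^{-2}\G$ fixed. Replace every other occurrence of $\D$ in \eqref{Gamma} and \eqref{system} by $Y$. This defines operators $\Gamma_Y$ and $S_Y$, in which $U_Y(t)$ is the pull-back by the flow of $Y$. The proof of \eqref{key} is unchanged. We shall show that $\Gamma_Y$ is invertible and take $R_Y=S_Y\Gamma_Y^{-1}$.

Let $\mathcal U$ be a small $C^2$-ball about $\G$, and write $|Y|_j=1+\|Y\|_{C^j}$. Below, $s\ge0$ is an integer, and the implied constants are uniform for $Y\in\mathcal U$ and $|t|\le T$.

\emph{Step 1. Basic estimates.} We use the interpolation inequality
\begin{equation}\label{interpolation}
\|W\|_{C^{m+j}}\|w\|_{s-j}\lesssim\|W\|_{C^m}\|w\|_s+\|W\|_{C^{m+s}}\|w\|_0,\qquad 0\le j\le s.
\end{equation}
By Gronwall's inequality and interpolation, the flow of $Y$ has $C^j$ norm $\lesssim|Y|_j$. The chain rule and \eqref{interpolation} then give
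\begin{equation}\label{flow}
\|U_Y(t)w\|_s\lesssim\|w\|_s+|Y|_{s+1}\|w\|_0,\qquad \|Z_t\|_{C^s}\lesssim|Y|_{s+1}.
\end{equation}
Here $Z$ is one of $X,X_\perp,V$, and $Z_t$ is the vector field $U_Y(t)ZU_Y(-t)$.

Calder\'on's commutator theorem \cite[Section~3.6]{T2} states that
\begin{equation}\label{calderon}
\|[W,\mathcal C']w\|_0\le C(\mathcal C')\,\|W\|_{C^1}\|w\|_0
\end{equation}
for every vector field $W$ and every pseudodifferential operator $\mathcal C'$ of order zero. Apply $s$ frame fields to $[W,\mathcal C]w$. By the Jacobi identity, the result is a sum of terms $[W',\mathcal C']w'$. In each term $W'$ is a $j$-fold bracket of $W$ with frame fields, $\mathcal C'$ is a fixed operator of order zero, and $w'$ is a derivative of $w$ of order at most $s-j$. So \eqref{calderon} and \eqref{interpolation} yield
\begin{equation}\label{commutator}
\|[W,\mathcal C]w\|_s\lesssim\|W\|_{C^1}\|w\|_s+\|W\|_{C^{s+1}}\|w\|_0.
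\end{equation}
We have
$$
[Z,\Gamma_Y]=\int_0^TU_Y(-t)[Z_t,\mathcal C]U_Y(t)\,dt-[Z,Y]B-Y[Z,B],
$$
and $B$ and $[Z,B]$ have order $-1$. Combining \eqref{interpolation}, \eqref{flow} and \eqref{commutator}, we get
\begin{equation}\label{ZGamma}
\|[Z,\Gamma_Y]w\|_s\lesssim\|w\|_s+|Y|_{s+2}\|w\|_0.
\end{equation}

\emph{Step 2. Invertibility.} Let $Y_r=\G+r(Y-\G)$ and $U_r=U_{Y_r}$, for $0\le r\le1$. Then $\p_rU_r(t)=W_{r,t}U_r(t)$, where
$$
W_{r,t}=\int_0^tU_r(t')(Y-\G)U_r(-t')\,dt'
$$
is a vector field with $\|W_{r,t}\|_{C^1}\lesssim\|Y-\G\|_{C^1}$. Consequently
$$
\p_r\big(U_r(-t)\,\mathcal C\,U_r(t)\big)=U_r(-t)[\mathcal C,W_{r,t}]U_r(t).
$$
By \eqref{calderon},
$$
\|\Gamma_Y-\Gamma\|_{L^2\to L^2}\lesssim\|Y-\G\|_{C^1}.
$$
Proposition~\ref{elliptic} shows that $\Gamma$ is invertible on $L^2$. After shrinking $\mathcal U$, so is $\Gamma_Y$, with a uniformly bounded inverse. Shrinking $\mathcal U$ again, $\Gamma_Y$ is elliptic, since its principal symbol depends continuously on $Y$. Hence $\Gamma_Y^{-1}$ is a pseudodifferential operator of order zero. In particular, $R_Y$ is bounded on all Sobolev spaces.

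\emph{Step 3. The tame estimate.} We prove by induction on $s$ that
\begin{equation}\label{inverse}
\|w\|_s\lesssim\|\Gamma_Yw\|_s+|Y|_{s+2}\|\Gamma_Yw\|_0
\end{equation}
for all smooth $w$. The case $s=0$ is Step 2. Assume \eqref{inverse} for $s$, and apply it to $Zw$. Since $\Gamma_YZw=Z\Gamma_Yw-[Z,\Gamma_Y]w$, estimate \eqref{ZGamma} gives
$$
\|Zw\|_s\lesssim\|\Gamma_Yw\|_{s+1}+\|w\|_s+|Y|_{s+2}\big(\|\Gamma_Yw\|_1+\|w\|_0\big).
$$
Bound $\|w\|_s$ and $\|w\|_0$ by \eqref{inverse}, and sum over the frame. We obtain
$$
\|w\|_{s+1}\lesssim\|\Gamma_Yw\|_{s+1}+|Y|_{s+2}\|\Gamma_Yw\|_1.
$$
By \eqref{interpolation}, the last term is $\lesssim\|\Gamma_Yw\|_{s+1}+|Y|_{s+3}\|\Gamma_Yw\|_0$. This completes the induction.

\emph{Step 4. Smooth dependence.} For $t_0\in\{0,T\}$, the maps $z\mapsto(\p_tz-Yz,\,z(t_0))$ form a smooth tame family on $C^\infty([0,T]\times SM)$. Their inverses are given by Duhamel's formula and are continuous. They are tame by \eqref{flow}, the time derivatives being estimated from the equation. By (T1) they are smooth tame. Therefore $y$ in \eqref{system} is a smooth tame function of $(Y,q)$, and so are $S_Yq$ and $\Gamma_Yq=y(0)-YBq$.

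The family $\Gamma_Y^{-1}$ is tame by \eqref{inverse}. It is continuous by \eqref{inverse} and the identity
$$
\Gamma_Y^{-1}-\Gamma_{Y'}^{-1}=\Gamma_Y^{-1}(\Gamma_{Y'}-\Gamma_Y)\Gamma_{Y'}^{-1}.
$$
A second application of (T1) shows that it is smooth tame. Hence so is $R_Y$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{5}
We first solve the linearized problem.

\begin{Lemma}\label{forms}
Let $(\sigma,a)$ be small and let $\eta$ be a real $1$-form on $SM$. There are a function $\dot\sigma$ and a $1$-form $\dot a$ on $M$, and a function $u$ and a vector field $W_0$ on $SM$, all real, such that
\begin{equation}\label{split}
\eta=\dot\theta+du-i_{W_0}\omega_{\sigma,a},\qquad \dot\theta:=\dot\sigma e^\sigma\alpha+\pi^*\dot a.
\end{equation}
They depend linearly on $\eta$ and are smooth tame functions of $(\sigma,a,\eta)$. If $\Omega=0$, $a=0$ and $\iota^*\eta=-\eta$, they can be chosen with $\dot a=0$, $u$ odd and $W_0$ invariant under $\iota$.
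\end{Lemma}
\begin{proof}
Let $Y=Y_{\sigma,a}$ be the admissible field \eqref{Y}. It lies in $\mathcal U$ when $(\sigma,a)$ is small. Put
$$
h=\eta(Y),\qquad u=2\operatorname{Re}\,\Pi_{\ge1}R_Yh,\qquad f=h-Yu.
$$
The function $u-R_Yh$ has no positive modes. So Proposition~\ref{tame} and \eqref{shift} give $\Pi_{\ge2}f=0$. As $f$ is real, it has degree one. Hence there are unique $\dot\sigma$ and $\dot a$ with
$$
f(x,v)=e^{\sigma(x)}\dot\sigma(x)+\dot a_x(v),
$$
that is, with $f=\dot\theta(Y)$.

The $1$-form $\eta-\dot\theta-du$ now annihilates $Y$. The kernel of $\omega_{\sigma,a}$ is spanned by $Y$, and $\alpha(Y)=1$. Therefore $W\mapsto i_W\omega_{\sigma,a}$ is a bundle isomorphism from $\ker\alpha$ onto the annihilator of $Y$. This determines a unique section $W_0$ of $\ker\alpha$ satisfying \eqref{split}. All these operations are smooth tame.

If $\Omega=0$ and $a=0$, then $\iota_*Y=-Y$. If also $\iota^*\eta=-\eta$, then $h$ is even. In this case replace $u$ by its odd part. This replaces $f$ by its even part, which is a function on $M$, so $\dot a=0$. The field $W_0$ is invariant by uniqueness.
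\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We parametrize the diffeomorphisms near the identity by small vector fields $Z$, setting $\psi_Z(p)=\exp_pZ(p)$. A variation $\dot Z$ corresponds to the vector field $W=\dot\psi\circ\psi^{-1}$, where $\psi=\psi_Z$. This correspondence is invertible, with
$$
\dot Z(p)=(d\exp_p)_{Z(p)}^{-1}\,W(\psi(p)),
$$
and it is smooth tame in both directions. The variation of the pull-back $\psi^*$ is $\psi^*L_W$.

(a) The exact $2$-forms on $SM$ form a tame direct summand of the space of $2$-forms, and Hodge theory provides a tame linear choice of primitives. The map
$$
P(\sigma,a,Z)=\psi_Z^*\omega_{\sigma,a}-\omega
$$
is smooth tame. Its values are exact, because $\psi_Z$ is isotopic to the identity. Its derivative is
$$
DP(\dot\sigma,\dot a,\dot Z)=\psi^*d\big(-\dot\theta+i_W\omega_{\sigma,a}\big).
$$
Given an exact form $\tau$, let $\eta$ be the chosen primitive of $-(\psi^{-1})^*\tau$. Apply Lemma~\ref{forms} and take $W=W_0$. Then $DP(\dot\sigma,\dot a,\dot Z)=\psi^*d(du-\eta)=\tau$. This is a smooth tame family of right inverses, and (T2) proves (a).

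(b) Write $\theta'=\theta_{\sigma,a_0+a}$ and $Y=Y_{\sigma,a}$. Then $\omega_{\sigma,a}=-d\theta'$. For small $(\sigma,a)$ we also have $\theta'(Y)=e^\sigma+(a_0+a)(v)>0$. Consider the smooth tame map
$$
P(\sigma,a,Z)=\psi_Z^*\theta',
$$
with values in the $1$-forms on $SM$. By Cartan's formula,
$$
DP(\dot\sigma,\dot a,\dot Z)=\psi^*\big(\dot\theta+d(\theta'(W))-i_W\omega_{\sigma,a}\big).
$$
Given a $1$-form $\tau$, apply Lemma~\ref{forms} to $\eta=(\psi^{-1})^*\tau$, and take
\begin{equation}\label{W}
W=W_0+\frac{u-\theta'(W_0)}{\theta'(Y)}\,Y.
\end{equation}
Then $\theta'(W)=u$ and $i_W\omega_{\sigma,a}=i_{W_0}\omega_{\sigma,a}$. So $DP(\dot\sigma,\dot a,\dot Z)=\tau$ by \eqref{split}, and (T2) proves (b).

(c) Restrict the map in (b) to $a_0=a=0$ and to $\iota$-invariant fields $Z$. Since $\iota$ is an isometry, $\psi_Z$ commutes with $\iota$. The restricted map
\begin{equation}\label{Pc}
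P(\sigma,Z)=\psi_Z^*(e^\sigma\alpha)
\end{equation}
therefore takes values in the $1$-forms $\tau$ with $\iota^*\tau=-\tau$. These symmetry conditions define tame direct summands. For such $\tau$, the last part of Lemma~\ref{forms} gives $\dot a=0$ and makes the field \eqref{W} invariant. Thus \eqref{Pc} has a smooth tame family of right inverses for its derivative, and (T2) applies again.
\end{proof}

\section{Proof of Theorem~\ref{flexible}}\label{6}
Here $M=S^2$ and $\Omega=0$. Let $\mathcal F$ be the space of real smooth functions $f$ on $M$ such that $f=Xu$ for some real, smooth, odd $u$. We need the following result, which is proved after the theorem.

\begin{Lemma}\label{kernel}
If $g$ is focusing, then $\mathcal F$ is infinite dimensional.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{flexible}]
For a conformal diffeomorphism $\Theta$ of $(S^2,g)$, write $\Theta^*g=e^{2\sigma_\Theta}g$. By uniformization these maps form a Lie group of dimension $6$. Let $E$ be the image of its Lie algebra under the derivative of $\Theta\mapsto\sigma_\Theta$ at the identity. By Lemma~\ref{kernel} there are $f_1,\dots,f_k\in\mathcal F$ which are independent modulo $E$. Choose a continuous linear map $\ell:C^\infty(M,\R)\to\R^k$ which vanishes on $E$ and sends the $f_j$ to the standard basis.

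Let $P$ be the map \eqref{Pc}. Write $x=(\sigma,Z)$ and $\ell(x)=\ell(\sigma)$, and let $Q(x)$ be the right inverse of $DP(x)$ constructed in Section~\ref{5}. If $f_j=Xu_j$, then $f_j\alpha-du_j$ annihilates $X$. As in \eqref{split} and \eqref{W}, there is an invariant field $W_j$ with $f_j\alpha+L_{W_j}\alpha=0$. So $e_j=(f_j,W_j)$ lies in $\ker DP(0)$. The vectors
$$
e_j(x)=e_j-Q(x)DP(x)e_j
$$
lie in $\ker DP(x)$ and are smooth tame functions of $x$. For small $x$, their images under $\ell$ form a basis of $\R^k$. Adding a suitable combination of the $e_j(x)$ to $Q(x)$, we obtain a smooth tame family of right inverses for the derivative of $(P,\ell)$. By (T2) there is a smooth family $(\sigma_s,Z_s)$, vanishing at $s=0$, such that
$$
P(\sigma_s,Z_s)=\alpha,\qquad \ell(\sigma_s)=s.
$$
We take $\psi_s=\psi_{Z_s}$.

Suppose that $e^{2\sigma_s}g$ is isometric to $g$ for some small $s$. The isometry is conformal, so $\sigma_s=\sigma_\Theta$ for some $\Theta$. The conformal maps with $|\sigma_\Theta|\le1$ form a compact set. Hence $\Theta$ is close to the isometry group of $g$. Composing with an isometry on the left does not change $\sigma_\Theta$. So we may assume that $\Theta=\exp\zeta$, where $\zeta$ is small and lies in a fixed complement of the Killing fields. Then $|\zeta|\lesssim\|\sigma_\Theta\|_{C^0}\lesssim|s|$. Since $\ell$ vanishes on $E$,
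$$
|s|=|\ell(\sigma_\Theta)|\lesssim|\zeta|^2\lesssim|s|^2.
$$
For small $s$ this forces $s=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{kernel}]
Let $\mathcal K$ be the space of smooth odd complex functions $u$ with $\Pi_{\le0}u=0$ and $\Pi_{\ge2}Xu=0$. For $u\in\mathcal K$, the function $Xu$ is even and has only the modes $0$ and $1$. So it is a function on $M$, and its real and imaginary parts belong to $\mathcal F$. Moreover $X$ is injective on $\mathcal K$: if $Xu=0$, then $u^2\in\mathfrak N^+=0$. It therefore suffices to show that $\mathcal K$ is infinite dimensional.

Suppose that it is finite dimensional. For an odd distribution $u$, define
$$
Ju=\Pi_{\ge1}\Big(u-\big[R_X\Pi_{\ge2}Xu\big]_{\rm odd}\Big).
$$
By Proposition~\ref{tame} and \eqref{shift}, $J$ sends smooth odd functions into $\mathcal K$. It is also continuous from $H^{s+1}$ to $H^s$ for every $s$. By density, it sends all odd distributions into $\mathcal K$. In particular,
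\begin{equation}\label{implication}
\text{if $u$ is odd and $\Pi_{\ge2}Xu$ is smooth, then $\Pi_{\ge1}u$ is smooth.}
\end{equation}
We construct a distribution which violates \eqref{implication}.

Take a characteristic covector $\xi$. By Lemma~\ref{control}, the function $\rho(\hat\varphi_t\xi)$ has consecutive simple zeros $t_0<t_1$ between which it is positive. Let $I=[t_0-\varepsilon,t_1+\varepsilon]$, with $\varepsilon>0$ small, so that $\rho<0$ at both endpoints. If the curve $\hat\varphi_t\xi$ is periodic in the cosphere bundle, its period exceeds $t_1-t_0$. We may thus assume that it is injective on $I$ in the cosphere bundle. By \cite[Theorem~26.1.5]{Ho}, there is a distribution $b$ whose wave front set is the cone generated by $\{\hat\varphi_t\xi:t\in I\}$, and such that $\operatorname{WF}(Xb)$ is the cone generated by the two endpoints. Put $u=b-\iota^*b$.

The flip preserves $\rho$, so $\operatorname{WF}(Xu)\subset\{\rho<0\}$. The operator $\mathcal C_-$ is elliptic on this set. Hence $Xu$ belongs to the range of $\mathcal C_-$ modulo a smooth function. As $\Pi_{\ge2}\,\mathcal C_-=0$, the function $\Pi_{\ge2}Xu$ is smooth.

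Now let $\xi'=\hat\varphi_t\xi$ with $t_0<t<t_1$. No orbit of the geodesic flow meets its own image under $\iota$. So $\xi'\notin\operatorname{WF}(\iota^*b)$, and therefore $\xi'\in\operatorname{WF}(u)$. On the other hand, $\mathcal C_+$ is elliptic at $\xi'$ and annihilates $\Pi_{\le0}u$, so $\xi'\notin\operatorname{WF}(\Pi_{\le0}u)$. It follows that $\Pi_{\ge1}u$ is not smooth, which contradicts \eqref{implication}.
\end{proof}

\end{document}
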